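\documentclass[12pt]{amsart}
\usepackage{times,amssymb,amsmath,amsthm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\newcommand\Cpx{{\mathbb C}}
\newcommand\Reals{{\mathbb R}}
\newcommand\Eb{{\mathbb E}}
\newcommand\Pb{{\mathbb P}}
\newcommand\Ec{{\mathcal E}}
\newcommand\Jc{{\mathcal J}}
\newcommand\eps{\epsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Large deviations for the single ring]
{The Eigenvalues of the Single Ring Ensembles Satisfy a Large Deviation Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Suppose that $U_n$ is a Haar orthogonal or Haar unitary matrix and that $D_n$
is a positive diagonal matrix whose eigenvalue distribution and normalized
log--determinant converge. Under an integrability condition on the large entries
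of $D_n$, the eigenvalue distribution of $U_nD_n$ satisfies a large deviation
principle at speed $n^2$, and we identify the rate function. We deduce such a
principle for the real and complex Feinberg--Zee ensembles with any confining
polynomial potential.
\end{abstract}
\maketitle

\section{Introduction.}

The single ring ensembles were introduced by Feinberg and Zee~\cite{FZ} as
non--Gaussian analogues of the Ginibre ensemble. They are the random
$n\times n$ matrices $X$ with density proportional to
\begin{equation}\label{eq:FZ}
\exp\big(-\tfrac{\beta n}2\Tr V(X^*X)\big),
\end{equation}
where $V$ is a polynomial, and $\beta=1$ or $2$ according as the entries are
real or complex. Given its singular values, such a matrix has the same
eigenvalues in law as
\[
X_n=U_nD_n,
\]
where $U_n$ is Haar distributed in the orthogonal or unitary group and $D_n$ is
the diagonal matrix of singular values. Guionnet, Krishnapur and
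Zeitouni~\cite{GKZ} proved, under regularity assumptions, that the eigenvalue
distribution $\mu_{X_n}$ converges to the Brown measure of an $R$--diagonal
operator. That measure had been computed by Haagerup and Larsen~\cite{HL}, and
it is supported on a single annulus. One of the assumptions was removed by
Rudelson and Vershynin~\cite{RV}; see also~\cite{HZ}.

It is natural to ask how likely $\mu_{X_n}$ is to be near some other measure.
For Ginibre matrices the answer is the large deviation principle of Ben Arous
and Zeitouni~\cite{BZ} and of Hiai and Petz~\cite{HP}. For truncations of Haar
unitaries it is due to Petz and R\'effy~\cite{PR}. These results start from an
eigenvalue density of Coulomb gas type, which a general $V$ or $D_n$ does not
provide. The Hermitization method of~\cite{GKZ} needs control of the smallest
singular values of $X_n-z$, and this control can fail on events that are far
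more likely than $e^{-cn^2}$. As far as we know, no large deviation principle
has been proved for~\eqref{eq:FZ} with general $V$, or for $U_nD_n$ with general
$D_n$. (The same question for matrices with independent entries is described as
widely open in~\cite{XZ}. We do not treat those matrices.)

In this paper we prove the principle for both models, over both the real and the
complex numbers. For $U_nD_n$ the speed is $\beta n^2/2$, and the rate function
is
\begin{equation}\label{eq:rateintro}
-\iint\log|z-w|\,d\mu(z)\,d\mu(w)+J_g(h_\mu)+c(g)
\end{equation}
on the measures $\mu$ allowed by the determinant (and, if $\beta=1$, by complex
conjugation). Here $g$ and $h_\mu$ are the decreasing quantile functions of the
logarithms of the squared singular values and of $\log|z|^2$ under $\mu$. The
functional $J_g$ is a Legendre transform of the limiting spherical integral, and
$c(g)$ is an explicit constant. We assume no regularity of $g$, and $D_n$ may
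have exponentially small entries. The latter is needed for~\eqref{eq:FZ}, where
such singular values cost nothing at speed $n^2$.

Our approach comes from the computation by Dykema, Jung and
Shlyakhtenko~\cite{DJS} of the free entropy dimension of DT--operators. They
bound the volume of a unitarily invariant set of matrices from below by passing
to upper triangular form, where Dyson's formula expresses it as a Vandermonde
factor times a volume of triangular matrices. They make the first factor large
by spreading out the eigenvalues, and they give up pieces of the matrix whose
dimension is a small fraction of $n^2$. They need the second factor only up to
$e^{O(n^2)}$. We follow the same plan, but we must find both factors up to
$e^{o(n^2)}$.

To outline how this is done, take $\beta=2$. Write $D_nQ=Q'R$, with $Q$ Haar
distributed, $Q'$ unitary and $R$ upper triangular with positive diagonal. When
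the singular values are fixed, the place of Dyson's formula is taken by an
identity of Dedieu and Shub~\cite{DS}. It says that the eigenvalues of $X_n$,
in random order, have the law of $z_k=R_{kk}e^{i\phi_k}$, with independent
uniform phases, reweighted by
\[
\frac1{n!}\prod_{k<l}|1-z_l/z_k|^2 .
\]
Since only $n$ phases are involved, we may spread them as we please at
negligible cost. It remains to understand the diagonal of $R$. We show that the
vector $(\log R_{kk}^2)$ is distributed, up to a linear tilt and a factor
$e^{o(n^2)}$, like the diagonal of $Q^*(\log D_n^2)Q$. For bounded matrices the
large deviations of such a diagonal were found by Belinschi, Guionnet and
Huang~\cite{BGH}. The very small singular values occupy a subspace of small
dimension, which we position by hand.

For $\beta=2$ the comparison with the additive model is exact. It is a form of
the Gelfand--Naimark formula, and it underlies the exact relation between
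singular values and eigenvalues found by Kieburg and K\"osters~\cite{KK}, which
is the earlier work closest to ours. For $\beta=1$ the comparison is not exact,
and we prove that the error is small by using interlacing. Independence of
$\beta$ at the scale $n^2$ is known for spherical integrals~\cite{GZ}, and has
been shown for Jack polynomials by other methods~\cite{GH}.

\section{Triangular matrices with prescribed singular values}

Throughout, $\theta=\beta/2$, and $G_n$ is $O(n)$ if $\beta=1$ and $U(n)$ if
$\beta=2$. The entries of $D=D_n$ are $s_1\ge\cdots\ge s_n>0$. We let $Q$ be Haar
distributed in $G_n$, and we let $R$ be the upper triangular matrix with positive
diagonal such that $R^*R=Q^*D^2Q$. Set
\[
a_k=\log s_k^2,\qquad H_k=\log R_{kk}^2,\qquad d_k=(Q^*aQ)_{kk},
\]
where $a$ also denotes the diagonal matrix with entries $a_k$.

Fix positive integers $n_1,\ldots,n_p$ with sum $n$, and consider flags of
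subspaces whose successive quotients have these dimensions. If $X$ leaves a flag
$F$ invariant, we write $B_1,\ldots,B_p$ for the maps that it induces on the
quotients. Spectra are counted with multiplicity. Put
\[
\Jc(B_1,\ldots,B_p)=\prod_{i<j}\ \prod_{z\in\spec B_i}\ \prod_{w\in\spec B_j}
|1-w/z|^\beta .
\]
The first lemma is the substitute for Dyson's formula. The argument is that of
Dedieu and Shub~\cite{DS}; see~\cite{ACSS} for real Grassmannians.

\begin{lemma}\label{lem:Dyson}
Let $R_1,\ldots,R_p$ be the diagonal blocks of $R$, of sizes $n_1,\ldots,n_p$.
Let $W_j\in G_{n_j}$ be Haar distributed, independently of each other and of $R$.
Almost surely, $X=UD$ has at most $n!$ invariant flags of the given type. If
$\Phi\ge0$ is a Borel function of the spectra of $p$ matrices, then
\[
\Eb\sum_{F:\,XF=F}\Phi(B_1,\ldots,B_p)
=\Eb\big[(\Phi\Jc)(W_1R_1,\ldots,W_pR_p)\big].
\]
\end{lemma}
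\begin{proof}
For a fixed flag $F$, the flag $UDF$ is uniformly distributed. The pairs $(U,F)$
with $UDF=F$ form a compact manifold of the same dimension as $G_n$. At such a
pair, let $T$ be the derivative at $F$ of the map $F'\mapsto UDF'$. The critical
points of the projection $(U,F)\mapsto U$ are the pairs for which $1-T$ is
singular. By Sard's theorem, almost no $U$ lies under a critical point. The
coarea formula for the two projections, which is the Kac--Rice formula for fixed
points, gives
\[
\Eb\sum_{F:\,XF=F}\Phi
=\int\Eb\big[\Phi\,|{\det}_\Reals(1-T)|\ \big|\ UDF=F\big]\,dF,
\]
where $dF$ is the uniform probability measure.

The map $T$ is block triangular, with diagonal blocks
$\xi\mapsto B_j\xi B_i^{-1}$ for $i<j$. Hence $|{\det}_\Reals(1-T)|=\Jc$. If this
is not zero, then the $B_j$ have disjoint spectra, and $F$ is determined by the
way in which the eigenvalues are distributed among them. This gives the bound
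$n!$.

Finally, write $F=QF_0$, where $F_0$ is the standard flag, and write $DQ=Q'R$
with $Q'\in G_n$. The condition $UDF=F$ says that $W=Q^*UQ'$ is block diagonal.
Under this condition $W$ is Haar distributed in the block diagonal group, and
$Q^*XQ=WR$.
\end{proof}

From now on we identify a vector $v\in\Reals^n$ with the step function on $(0,1]$
that equals $v_k$ on $(\frac{k-1}n,\frac kn]$. The symbols $\int v$, $\|v\|_1$
and $\la f,v\ra=\int fv$ refer to Lebesgue measure on $(0,1)$. We put
$r(t)=1-t$. Our standing hypothesis on $a=a^{(n)}$ is the following.
\begin{itemize}
\item[(H)] The functions $a$ converge in measure to a function $g$, their
positive parts are uniformly integrable, and $\int a$ converges to a real
number $m$.
\end{itemize}
Then $\|a\|_1$ is bounded, $g$ is nonincreasing and integrable, and
$m\le\int g$. The inequality is strict when a vanishing fraction of the singular
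values contributes to the normalized log--determinant. Everything below holds
equally along a subsequence of values of $n$. Define
\[
c(g)=\frac12\int_0^1\!\!\int_0^1
\log\frac{e^{g(s)}-e^{g(t)}}{g(s)-g(t)}\,ds\,dt,
\]
where a difference quotient at equal arguments is read as a derivative.

The next lemma compares the diagonal of $R$ with that of $Q^*aQ$.

\begin{lemma}\label{lem:compare}
Under {\rm(H)}, uniformly over Borel functions $\Psi\ge0$ on $\Reals^n$,
\[
\Eb\,\Psi(H)=e^{-\theta n^2c(g)+o(n^2)}\,
\Eb\Big[\Psi(d)\exp\Big(\theta\sum_{k=1}^n(n-k)d_k\Big)\Big].
\]
\end{lemma}
\begin{proof}
Assume first that the $a_k$ are distinct. For a Haar conjugate of a selfadjoint
matrix, the spectra of the upper left corners form a Markov chain~\cite{N}.
Given the spectrum $x$ of the $k\times k$ corner, the spectrum $y$ of the next
smaller corner interlaces $x$ and has density
\[
\frac{\Gamma(k\theta)}{\Gamma(\theta)^k}
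\prod_{i<j}|y_i-y_j|\ \prod_{i<j}|x_i-x_j|^{1-2\theta}\
\prod_{i,j}|x_i-y_j|^{\theta-1}.
\]
We use this in two ways to produce a random interlacing array $(x^k_i)$ with top
row $x^n=a$. In the first, the rows are the spectra of the corners of $Q^*aQ$.
In the second, they are the logarithms of the spectra of the corners of
$Q^*e^aQ$. Let $t_k$ be the sum of row $k$, with $t_0=0$. Then $t_k-t_{k-1}$
equals $d_k$ in the first case and $H_k$ in the second.

We have $|e^x-e^y|=|x-y|\exp(\frac{x+y}2+\psi(x-y))$, where
$\psi(x)=\log\frac{\sinh(x/2)}{x/2}$. Put
\[
S_k=\sum_{i<j}\psi(x^k_i-x^k_j),\qquad
E_k=\sum_{i,j}\psi(x^k_i-x^{k-1}_j)-S_k-S_{k-1}.
\]
Take the logarithm of the ratio of the second transition density to the first,
including the Jacobian $e^{t_{k-1}}$. The result is
\[
\frac\theta2\big(kt_{k-1}-(k-1)t_k\big)+\theta(S_{k-1}-S_k)+(\theta-1)E_k.
\]
Summing over $k$, we find that the second array has density
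\begin{equation}\label{eq:density}
\prod_{i<j}\Big(\frac{e^{a_i}-e^{a_j}}{a_i-a_j}\Big)^{-\theta}
\exp\Big(\theta\sum_{k<n}t_k+(\theta-1)\sum_{k=2}^nE_k\Big)
\end{equation}
with respect to the first. Note that $\sum_{k<n}t_k=\sum_k(n-k)(t_k-t_{k-1})$.

We now estimate $E_k$. Let
$\pi=\sum_i\delta_{x^k_i}-\sum_j\delta_{x^{k-1}_j}$, so that
\[
E_k=-\frac12\iint\psi(x-y)\,d\pi(x)\,d\pi(y).
\]
The measure $\pi$ has total mass $1$. By interlacing, its distribution function
$F_\pi$ takes only the values $0$ and $1$. Thus
$\iint|x-y|\,d\pi\,d\pi=2\int F_\pi(1-F_\pi)=0$, and we may replace $\psi(x)$ by
$\omega(|x|)$, where
\[
\omega(x)=\psi(x)-\frac x2=\log\frac{1-e^{-x}}x
=-\int_0^\infty\min(x,L)\,\omega''(L)\,dL\qquad(x\ge0).
\]
Here $0\le\omega''(L)\le\min(1,L^{-2})$ and $\int_0^\infty\omega''=\frac12$. The
function $v\mapsto\pi((v,v+L])$ takes values in $\{-1,0,1\}$ and has integral
$L$. Let $A_L$ be the set where it equals $-1$. Then
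\[
\iint\min(|x-y|,L)\,d\pi\,d\pi=L-\int\pi((v,v+L])^2\,dv=-2|A_L|,
\]
and so $E_k=-\int_0^\infty|A_L|\,\omega''(L)\,dL$.

The set $A_L$ lies in $[a_n,a_1]$, which has length at most $Cn$. Moreover, if
$v\in A_L$, then $(v,v+L]$ contains a point of row $k-1$. Given $\eps>0$, choose
$M$ so that for large $n$ at most $\eps n-1$ of the $a_i$ lie outside $[-M,M]$.
By interlacing, the same holds in every row. Therefore
$|A_L|\le2M+\min(\eps nL,Cn)$, and
\[
|E_k|\le M+C'\eps n\log(2+C/\eps).
\]
This proves that $\sum_kE_k=o(n^2)$, uniformly over arrays. The bounds do not
involve the gaps between the $a_i$. Hence the resulting inequalities between the
laws of $H$ and $d$ extend by continuity to repeated entries.

It remains to evaluate the product in~\eqref{eq:density}. For $i<j$, the
logarithm of the difference quotient is $a_i+\omega(a_i-a_j)$. The first terms
sum to $n^2(\la r,a\ra+o(1))$. Since $a$ is monotone, (H) gives $a\to g$ in
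$L^1(0,1-\eps)$, and $r\le\eps$ on the rest of the interval. Thus
$\la r,a\ra\to\la r,g\ra$. The second terms are uniformly integrable, because
$|\omega(x)|\le\log(1+x)$. So the product is $e^{-\theta n^2c(g)+o(n^2)}$.
\end{proof}

We will use two known results about the vector $d$. In both, $a$ is uniformly
bounded and converges in measure to $g$.

The first is the theorem of Guionnet and Zeitouni~\cite{GZ}. If vectors
$f^{(n)}$ are uniformly bounded and converge in measure to $f$, then the limit
\[
\Lambda(f,g)=\lim_{n\to\infty}\frac1{\theta n^2}
\log\Eb\exp\big(\theta n^2\la f^{(n)},d\ra\big)
\]
exists and depends only on the distributions of $f$ and $g$. It is the same for
$\beta=1$ and $2$, and it is given in~\cite{GZ} by a variational formula. From
the definition, $\Lambda$ is symmetric in its two arguments, is convex in each,
and satisfies
\begin{equation}\label{eq:Lip}
|\Lambda(f,g)-\Lambda(f,g')|\le\|f\|_\infty\|g-g'\|_1.
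\end{equation}
We use~\eqref{eq:Lip} to extend it to $f\in L^\infty$ and $g\in L^1$.

The second is Theorem~1.1 of~\cite{BGH}. The empirical distribution of
$d_1,\ldots,d_n$ satisfies a large deviation principle at speed $\theta n^2$, and
the rate at the distribution of a function $h$ is
\[
J^0_g(h)=\sup_{f\in L^\infty}\big(\la f,h\ra-\Lambda(f,g)\big).
\]
This is infinite unless $h$ is majorized by $g$, and in particular unless
$\int h=\int g$. The coordinates of $d$ are exchangeable and $n!=e^{o(n^2)}$.
Consequently, for every $\eps>0$,
\begin{equation}\label{eq:BGH}
\liminf_{n\to\infty}\frac1{\theta n^2}\log\Pb(\|d-h\|_1<\eps)\ge-J_g^0(h).
\end{equation}

Under (H) the right functional is a one--sided version of $J^0_g$. For
$h\in L^1$, let
\[
J_g(h)=\sup_{0\le f\in L^\infty}\big(\la f,h\ra-\Lambda(f,g)\big),\qquad
K_g(h)=J_g(h)-\la r,h\ra+c(g).
\]
If $h$ is nonincreasing, we may restrict the supremum to nonincreasing $f$, by
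rearrangement. We may further require $f$ to vanish near $1$, since
$\Lambda(\cdot,g)$ is continuous under bounded convergence in measure.

The following lemma gives matching upper and lower estimates for the diagonal
of $R$.

\begin{lemma}\label{lem:diag}
Assume {\rm(H)}.
\begin{itemize}
\item[(i)] If $\sigma\in[0,\infty)^n$, and $\sigma/n$ is uniformly bounded and
converges in measure to $f$, then
\[
\limsup_{n\to\infty}\frac1{\theta n^2}\log
\Eb\exp\Big(\theta\sum_k(\sigma_k-n+k)H_k\Big)\le\Lambda(f,g)-c(g).
\]
\item[(ii)] If $h\in L^1$ and $\int h\ge m$, then for every $\eps>0$,
\[
\liminf_{n\to\infty}\frac1{\theta n^2}\log
\Pb\Big(\int_0^{1-\eps}|H-h|<\eps\Big)\ge-K_g(h).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Let $a^M$ and $g^M$ be the truncations of $a$ and $g$ to $[-M,M]$. Write
$a=a^M+a^+-a^-$, where $a^+=(a-M)_+$ and $a^-=(-a-M)_+$, and decompose
$d=d^M+d^+-d^-$ accordingly. We write $o_M(1)$ for a quantity that tends to zero
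when first $n\to\infty$ and then $M\to\infty$. With $\Delta=\int g-m$, hypothesis
(H) gives
\[
\|d^+\|_1=\|a^+\|_1=o_M(1),\qquad\|d^-\|_1=\|a^-\|_1=\Delta+o_M(1).
\]

For (i), apply Lemma~\ref{lem:compare}. Since $\sigma\ge0$ and $d^-\ge0$, we have
\[
\sum_k\sigma_kd_k\le\sum_k\sigma_kd^M_k+n^2o_M(1).
\]
The claim follows from the definition of $\Lambda(f,g^M)$ and
from~\eqref{eq:Lip}.

For (ii), we may assume $J_g(h)<\infty$. We first choose a target for $d^M$. Let
$\delta=\|g-g^M\|_1$, and choose $N=N(M)\to\infty$ with $N\delta\to0$. The
functional $J^0_{g^M}$ is convex and weak$^*$ lower semicontinuous, its domain is
bounded in $L^\infty$, and its conjugate is $\Lambda(\cdot,g^M)$. By the minimax
theorem and~\eqref{eq:Lip},
\begin{align*}
\min_{h'}\big(J^0_{g^M}(h')+N\|(h-h')_+\|_1\big)
&=\sup_{0\le f\le N}\big(\la f,h\ra-\Lambda(f,g^M)\big)\\
&\le J_g(h)+N\delta .
\end{align*}
Let $h'$ be a minimizer and put $w=(h'-h)_+$. Since $J^0_{g^M}\ge0$,
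$\int h'=\int g^M$ and $\int h\ge m$, we get
\begin{equation}\label{eq:target}
\begin{gathered}
J^0_{g^M}(h')\le J_g(h)+o_M(1),\\
\|h'-w-h\|_1=o_M(1),\qquad \textstyle\int w\le\Delta+o_M(1).
\end{gathered}
\end{equation}
As $h'$ is majorized by $g^M$, the functions $w$ are uniformly integrable when
$M$ varies.

Fix $\eta>0$. We claim that for large $M$ there is a vector $b'\ge0$, supported
in $[1-\eta,1]$ and with $\|b'\|_1\le\Delta+1$, such that
\begin{equation}\label{eq:claim}
\Pb\big(\|d-(h-b')\|_1\le C\eta\big)\ge\exp\big(-\theta n^2(J_g(h)+o_M(1))\big),
\end{equation}
where $C$ depends only on $\Delta$. If $\Delta=0$, then $w$ and $d^-$ are
$o_M(1)$ in $L^1$, and the claim follows from~\eqref{eq:BGH} with $b'=0$.

Suppose that $\Delta>0$. Let $q$ be the number of nonzero entries of $a^-$.
Since $g$ is integrable, $Mq/n=o_M(1)$. By truncating $w$, averaging it over the
$n$ intervals and multiplying it by a factor $1-o_M(1)$, we find a vector
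$b''\ge0$ that is bounded independently of $M$ and satisfies
\[
\|b''-w\|_1\le\eta,\qquad \textstyle\int b''\le\int a^-.
\]
Let $b'$ be constant on the last $\lfloor\eta n\rfloor$ coordinates and zero
elsewhere, with the constant chosen so that $b=b''+b'$ has the same sum as $a^-$.
The entries of $b$ are bounded independently of $M$. For large $M$ they are
therefore smaller than $q^{-1}\sum_ka^-_k$, and it follows that $b$ is majorized
by $a^-$. By Horn's theorem, $b$ is the diagonal of a real orthogonal conjugate
of $a^-$.

The vector $d^-$ depends only on the $n\times q$ matrix $Y$ formed by the last
$q$ columns of $Q^*$. We have just found a value $Y_0$ of $Y$ for which $d^-=b$.
If $\|Y-Y_0\|\le\eta$ in operator norm, then estimating the diagonal by the trace
norm gives $\|d^--b\|_1\le2\eta\|a^-\|_1$. The possible values of $Y$ can be
covered by $(3/\eta)^{2nq}$ balls of radius $\eta$ and of equal probability.
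Hence
\[
\Pb(\|Y-Y_0\|\le\eta)\ge(\eta/3)^{2nq}=e^{-n^2o_M(1)}.
\]

Conditioning on $Y$ hardly affects $d^M$. Indeed, let $Q_0$ be an independent
Haar matrix. Choose $W\in G_n$ that carries the last $q$ columns of $Q_0^*$ to
$Y$, that depends only on these columns and on $Y$, and for which $W-1$ has rank
at most $2q$. Then $WQ_0^*$ has the conditional law of $Q^*$ given $Y$.
Conjugation by $W$ changes $Q_0^*a^MQ_0$ by a matrix of rank at most $4q$ and
norm at most $2M$. So it changes the diagonal by at most $8Mq/n=o_M(1)$ in $L^1$.
Applying~\eqref{eq:BGH} to $Q_0$, $a^M$ and $h'$, and using~\eqref{eq:target}, we
obtain~\eqref{eq:claim}.

Since $r\le\eta$ on the support of $b'$, on the event in~\eqref{eq:claim} we have
\[
\sum_k(n-k)d_k\ge n^2(\la r,h\ra-C'\eta).
\]
If $\eta$ is small, we also have $\int_0^{1-\eps}|d-h|<\eps$ there. Now apply
Lemma~\ref{lem:compare}, and let $M\to\infty$ and then $\eta\to0$.
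\end{proof}

\section{The Main Result}

We begin with some remarks on the Vandermonde factor. For nonzero $z$ and $w$,
let $\zeta=w/z$ if $|w|\le|z|$, and let $\zeta=z/w$ otherwise. For $0<u\le1$ put
\[
\kappa_u(z,w)=\log|1-u\zeta|,\qquad
\Ec_u(\mu)=-\iint\kappa_u\,d\mu\,d\mu,
\]
where $\mu$ is a probability measure on $\Cpx\setminus\{0\}$. We omit the
subscript when $u=1$. For $u<1$ the kernel $\kappa_u$ is bounded and continuous,
and
\begin{equation}\label{eq:Fourier}
\Ec_u(\mu)=\sum_{k\ge1}\frac{u^k}k\iint
e^{-k|\log|z/w||}\cos(k\arg(z/w))\,d\mu(z)\,d\mu(w).
\end{equation}
We have $\kappa_u\le\log2$. Also $|1-u\zeta|^2\ge u|1-\zeta|^2$, so that
\begin{equation}\label{eq:kappa}
\kappa\le\kappa_u-\tfrac12\log u.
\end{equation}
Together with Fatou's lemma, this shows that $\Ec_u(\mu)\to\Ec(\mu)$ as $u\to1$.

The kernel $e^{-k|x-y|}$ is strictly positive definite on $\Reals$, so each term
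of~\eqref{eq:Fourier} is nonnegative. It follows that $\Ec(\mu)\ge0$, with
equality exactly when $\mu$ is rotation invariant. It also follows that rotating
$\mu$ by an independent random angle does not increase $\Ec$, since this
multiplies each term by a number in $[0,1]$.

Call $\mu$ \emph{admissible} if $\log|z|$ is $\mu$--integrable and, in case
$\beta=1$, if $\mu$ is also invariant under complex conjugation. For such $\mu$,
let $h_\mu$ be the nonincreasing function on $(0,1)$ that has the distribution of
$\log|z|^2$. Then $\iint\log\max(|z|,|w|)\,d\mu\,d\mu=\la r,h_\mu\ra$, so the
quantity~\eqref{eq:rateintro} equals
\[
I_g(\mu):=\Ec(\mu)+K_g(h_\mu).
\]
We put $I_g(\mu)=\infty$ if $\mu$ is not admissible. Probability measures on
$\Cpx$ are given the weak topology, with the bounded Lipschitz metric.

\begin{theorem}\label{thm:main}
Let $\beta\in\{1,2\}$, let $U_n$ be Haar distributed in $G_n$, and let $D_n$
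satisfy {\rm(H)}. Then the eigenvalue distribution of $U_nD_n$ satisfies the
large deviation principle at speed $\beta n^2/2$, with good rate function
\[
I_{g,m}(\mu)=\begin{cases}
I_g(\mu)&\text{if $\mu$ is admissible and }\int\log|z|^2\,d\mu\ge m,\\
\infty&\text{otherwise.}
\end{cases}
\]
\end{theorem}

For example, if $g=0$, then the rate is $-\iint\log|z-w|\,d\mu\,d\mu$ on the
admissible measures in the closed unit disk with $\int\log|z|^2\,d\mu\ge m$. For
$m=0$ these measures live on the circle. Changing a single entry of $D_n$ can
make $m$ negative, and this lets all the eigenvalues into the disk. Thus the
rate does depend on $m$.

\begin{proof}
Let $z_1,\ldots,z_n$ be the eigenvalues of $X=U_nD_n$ in order of decreasing
modulus, and put $\ell_k=\log|z_k|^2$. By Weyl's inequalities, $\ell$ is
majorized by $a$. So the positive parts of $\ell$ are uniformly integrable,
$\|\ell\|_1$ is bounded, and $\int\ell\to m$. It follows that $\mu_X$ stays in a
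fixed compact set, and that every limit $\mu$ of possible values of $\mu_X$ is
admissible with $\int h_\mu\ge m$. Any other measure has a neighborhood whose
probability is zero for large $n$. By Theorem~4.1.11 and Lemma~1.2.18
of~\cite{DZ}, it suffices to fix an admissible $\mu$ with $\int h_\mu\ge m$ and
to show that the upper and lower limits of
\[
\frac1{\theta n^2}\log\Pb(\mu_X\in B(\mu,\eps))
\]
both tend to $-I_g(\mu)$ as $\eps\to0$. Write $h=h_\mu$.

\smallskip\noindent{\it The upper bound.}
Here $o_\eps(1)$ denotes a quantity that tends to zero when first $n\to\infty$
and then $\eps\to0$. Fix $u<1$, and fix a bounded nonincreasing $f\ge0$ that
vanishes near $1$.

The matrix $X$ has an invariant flag along which its eigenvalues appear in order
of decreasing modulus. The blocks have size one, except that for $\beta=1$ each
pair of conjugate nonreal eigenvalues occupies a block of size two. There are at
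most $2^n$ types of such flags, so it is enough to bound the probability for one
type, which may depend on $n$.

Let $k'$ be the last index of the block containing $k$, and put
\[
\lambda_k=nf(k'/n)-(n-k'),\qquad \sigma_k=\lambda_k+n-k\ge0 .
\]
Then $\lambda$ is constant on blocks, and $\sigma/n\to f$ boundedly in measure.

Suppose that $\mu_X\in B(\mu,\eps)$. For each $\eta>0$, the monotone function
$\ell$ is within $o_\eps(1)$ of $h$ in $L^1(0,1-\eta)$. If $\eta$ is small, then
$|\lambda/n|\le\eta$ on the rest of the interval. Hence
\[
\sum_k\lambda_k\ell_k=n^2\big(\la f-r,h\ra+o_\eps(1)\big).
\]
Because the eigenvalues are ordered, $\log\Jc$ is $\theta$ times the sum of
$\kappa(z_k,z_l)$ over the ordered pairs $(k,l)$ that lie in different blocks.
By~\eqref{eq:kappa}, and since $\mu$ has no atom at $0$,
\[
\log\Jc\le\theta n^2\big(-\Ec_u(\mu)-\tfrac12\log u+o_\eps(1)\big).
\]

Let $\Phi$ be the indicator that the block spectra are arranged as above and
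have empirical distribution in $B(\mu,\eps)$, and apply Lemma~\ref{lem:Dyson}.
The matrix $WR$ has the same singular values as $D$, so the last two estimates
also hold for it wherever $\Phi=1$. Moreover, $|\det W_jR_j|=\det R_j$ and
$\lambda$ is constant on blocks, so $\sum\lambda_k\ell_k=\sum\lambda_kH_k$ for
this matrix. The probability in question is therefore at most
\[
\exp\Big(-\theta n^2\big(\Ec_u(\mu)+\tfrac12\log u+\la f-r,h\ra+o_\eps(1)\big)\Big)
\ \Eb\exp\Big(\theta\sum_k\lambda_kH_k\Big).
\]
Apply Lemma~\ref{lem:diag}(i), and let $\eps\to0$ and $u\to1$. Taking the best
$f$ gives the bound $-\Ec(\mu)-K_g(h)$.

\smallskip\noindent{\it The lower bound.}
We may assume $I_g(\mu)<\infty$. Write $\mu$ as the law of $e^{h(t)/2+i\phi}$,
where $t$ is uniform in $(0,1)$ and $\phi$ has conditional law $p_t$. Rotating by
a small independent angle with a bounded symmetric density changes $\mu$ only
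slightly, preserves $h$, and does not increase $\Ec$. So we may assume that the
$p_t$ have uniformly bounded densities. They are symmetric if $\beta=1$.

If $\beta=2$, we use blocks of size one. The eigenvalues of the blocks $W_jR_j$
are then $e^{H_j/2+i\phi_j}$, with independent uniform phases $\phi_j$.

If $\beta=1$, we use blocks of size two, followed by one of size one if $n$ is
odd. Let $\rho_j=(\det R_j)^{1/2}$ for a block of size two. With probability
$\frac12$ the matrix $W_j$ is a rotation. In that case $\Tr W_jR_j$ has the
arcsine law on $[-v,v]$, where $v\in[2\rho_j,2s_1]$ is the sum of the singular
values of $R_j$. If the trace equals $2\rho_j\cos\phi_j$, then the eigenvalues
are $\rho_je^{\pm i\phi_j}$. Thus, given $R$, such eigenvalues occur with
density at least
\begin{equation}\label{eq:angle}
\frac{\rho_j\sin\phi_j}{2\pi s_1}\qquad(0<\phi_j<\pi).
\end{equation}
By Weyl's inequalities for $R$, the norm $\|H\|_1$ is bounded, so
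$\sum_j|\log\rho_j|=O(n)$. By (H), $\log^+s_1=o(n)$.

Fix $\delta>0$, and fix a value of $R$ with $\int_0^{1-\delta}|H-h|<\delta$. Let
$\Pb'$ be the law under which the $\phi_j$ are independent and the law of
$\phi_j$ is the average of $p_t$ over the interval belonging to block $j$. For
$\beta=1$ this law is folded onto $(0,\pi)$, and a last block of size one keeps
its law. Let $\mathcal G$ be the event that the empirical distribution of the
resulting eigenvalues lies in $B(\mu,\eps)$. If $\delta$ is small, then
$\Pb'(\mathcal G)\to1$ by the law of large numbers, uniformly in $R$.

Let $Z$ be the sum of $\kappa$ over the ordered pairs of eigenvalues that lie in
different blocks. We have $\log|1-w/z|\ge\kappa(z,w)$ whichever of $z$ and $w$ is
larger, and so $\log\Jc\ge\theta Z$. Consider the integral of $\kappa$ against
two angular densities that are bounded by a fixed constant. It is bounded, and it
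is uniformly continuous in the logarithm of the ratio of the radii and in the
densities, regarded as elements of $L^1$. Therefore
\[
\Eb'Z=-n^2\big(\Ec(\mu)+o_\delta(1)\big),
\]
uniformly in $R$. Since $Z\le n^2\log2$ and $\Pb'(\mathcal G)\to1$, the right
side is also a lower bound for $\Eb'[Z\mid\mathcal G]$.

The true law of the eigenvalues given $R$ dominates $e^{-O(n)}\Pb'$ if
$\beta=2$. If $\beta=1$, then by~\eqref{eq:angle} it dominates
$e^{-o(n^2)}\prod_j\sin\phi_j\cdot\Pb'$, and $\Eb'\sum_j|\log\sin\phi_j|=O(n)$.
In both cases, Jensen's inequality under $\Pb'(\,\cdot\mid\mathcal G)$ gives
\[
\Eb[\Jc\,1_{\mathcal G}\mid R]\ge
\exp\big(-\theta n^2(\Ec(\mu)+o_\delta(1))\big).
\]
By Lemma~\ref{lem:Dyson},
$\Pb(\mu_X\in B(\mu,\eps))\ge\Eb[\Jc\,1_{\mathcal G}]/n!$. Applying
Lemma~\ref{lem:diag}(ii) and letting $\delta\to0$, we get the lower bound
$-\Ec(\mu)-K_g(h)$.
\end{proof}

We next identify the zero of the rate function. Let $S$ be Voiculescu's
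$S$--transform of the distribution of $e^g$, and let $\mu_g$ be the rotation
invariant measure with $h_{\mu_g}(t)=-\log S(-t)$. This is the Brown measure of
the corresponding $R$--diagonal operator~\cite{HL,HS}.

\begin{corollary}\label{cor:zero}
The only zero of $I_{g,m}$ is $\mu_g$. Thus, under {\rm(H)}, for every $\eps>0$
there is $\gamma>0$ such that
$\Pb(\mu_{X_n}\notin B(\mu_g,\eps))\le e^{-\gamma n^2}$ for all large $n$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} implies that a zero $\mu$ exists. Put $h=h_\mu$. To
compute $\Lambda(\cdot,g)$, we may use a sequence $a$ that converges to $g$ in
$L^1$. Lemma~\ref{lem:compare} then gives, for every bounded $\chi$,
\begin{equation}\label{eq:Laplace}
\Lambda(r+\chi,g)-c(g)=\lim_{n\to\infty}\frac1{\theta n^2}
\log\Eb\exp\big(\theta n^2\la\chi,H\ra\big).
\end{equation}
In particular $\Lambda(r,g)=c(g)$, so $K_g\ge0$. Hence $\Ec(\mu)=K_g(h)=0$. This
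means that $\mu$ is rotation invariant and that
\begin{equation}\label{eq:subgrad}
\la\chi,h\ra\le\Lambda(r+\chi,g)-c(g)\qquad\text{whenever }r+\chi\ge0.
\end{equation}

Let $H^M$ be defined from the truncation $a^M$ and the same $Q$. Each $R_{kk}^2$
is a Schur complement, so it increases with $a$. Since also $\int H=\int a$, we
have $\|H-H^M\|_1\le\|a-a^M\|_1$.

Fix $t\in(0,1)$. Up to $O(M/n)$, the integral $\int_0^tH^M$ is $n^{-1}$ times the
log--determinant of the $\lfloor tn\rfloor\times\lfloor tn\rfloor$ corner of
$Q^*e^{a^M}Q$. By asymptotic freeness and the formula for the determinant of a
free compression~\cite{K}, its mean tends to $-\int_0^t\log S_M(-x)\,dx$, where
$S_M$ is the $S$--transform associated with $g^M$. As a function of $Q$ it is
$C_Mn^{-1/2}$--Lipschitz for the Hilbert--Schmidt norm, and it is unchanged by a
change of sign in a column of $Q$. So it is subgaussian with variance at most
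$C_M'n^{-2}$; see \cite[\S4.4]{AGZ}.

Now take $\chi=v1_{(0,t)}$, where $v$ is small and of either sign.
By~\eqref{eq:Laplace} and~\eqref{eq:subgrad},
\[
v\int_0^th\le-v\int_0^t\log S_M(-x)\,dx+C_M''v^2+|v|\,\|g-g^M\|_1 .
\]
Letting $v\to0$ from both sides, and then $M\to\infty$, we obtain
$h(t)=-\log S(-t)$ almost everywhere.
\end{proof}

Finally, we turn to the ensembles~\eqref{eq:FZ}. For a probability measure $\nu$
on $[0,\infty)$, let
\[
P(\nu)=\int V\,d\nu-\iint\log|x-y|\,d\nu(x)\,d\nu(y)-C_V,
\]
where $C_V$ is chosen so that $\min P=0$, and $P(\nu)=\infty$ if
$\int V\,d\nu=\infty$. Write $\nu_g$ for the distribution of $e^g$.

\begin{theorem}\label{thm:FZ}
Let $\beta\in\{1,2\}$, and let $V$ be a real polynomial of degree $p\ge1$ with
positive leading coefficient. If $X$ has density proportional to~\eqref{eq:FZ},
then $\mu_X$ satisfies the large deviation principle at speed $\beta n^2/2$. The
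rate function is good, and it is the lower semicontinuous regularization of
\[
I^V(\mu)=\inf\{I_g(\mu)+P(\nu_g)\mid g\in L^1\text{ nonincreasing}\}.
\]
\end{theorem}
\begin{proof}
The squared singular values $x_k$ have joint density proportional to
\begin{equation}\label{eq:gas}
\prod_{i<j}|x_i-x_j|^\beta\prod_kx_k^{\theta-1}e^{-\theta nV(x_k)}.
\end{equation}
We use three standard facts about their empirical distribution $\nu_n$; see
\cite[Chapter~5]{HP} and \cite[\S2.6]{AGZ}.
\begin{itemize}
\item It satisfies the large deviation principle at speed $\theta n^2$, with
rate $P$.
\item For a measure carried by $[\delta,\delta^{-1}]$, the lower bound still
holds if all the $x_k$ are required to lie in this interval.
\item We have $\Pb(\int x^p\,d\nu_n>L)\le e^{-\gamma(L)n^2}$ for large $n$, where
$\gamma(L)\to\infty$ as $L\to\infty$.
\end{itemize}
The third fact and Weyl's inequalities show that $\mu_X$ is exponentially tight.

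Put $m_n=\int\log x\,d\nu_n$, and consider the compact sets
\[
\Pi_L=\Big\{(\nu,m)\ \Big|\ \int x^p\,d\nu\le L,\ \ -L\le m\le\int\log x\,d\nu\Big\}.
\]
Every sequence of singular values for which $(\nu_n,m_n)$ converges in $\Pi_L$
satisfies (H). Hence, given $(\nu_g,m)\in\Pi_L$, a set of measures and a
tolerance, the bounds of Theorem~\ref{thm:main} hold for the conditional law of
$\mu_X$, within that tolerance, uniformly for large $n$ and for $(\nu_n,m_n)$ in
some neighborhood of $(\nu_g,m)$ in $\Pi_L$.

For the upper bound, we remove very small determinants by a translation. Suppose
that $\int x^p\,d\nu_n\le L$, and let $w$ be uniform in $[-\eta,\eta]$, where
$\eta<1$. The quantity $n^{-1}\log|\det(X-w)|$ is at most $C_L$, and its mean
over $w$ is at least $\log\eta-1$. So for at least half of the values of $w$, the
pair $(\nu_n,m_n)$ of $X-w$ lies in $\Pi_{L'}$, where $L'$ depends only on $L$
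and $\eta$. The translation moves each eigenvalue and each singular value by at
most $\eta$. In particular, it changes~\eqref{eq:FZ} by a factor of at most
$e^{C_L\eta n^2}$. Let $F$ be a compact set of measures and let $F^\eta$ be its
closed $\eta$--neighborhood. Then
\[
\Pb(\mu_X\in F)\le e^{-\gamma(L)n^2}
+2e^{C_L\eta n^2}\,\Pb\big(\mu_X\in F^\eta,\ (\nu_n,m_n)\in\Pi_{L'}\big).
\]
Cover $\Pi_{L'}$ by finitely many small neighborhoods. In each of them, use the
upper bound for $\nu_n$ and the conditional upper bound for $\mu_X$. Since
$I_{g,m}\ge I_g$, the last probability decays at rate at least
$\inf_{F^\eta}I^V$. Letting $\eta\to0$ and then $L\to\infty$ gives the upper
bound.

For the lower bound, fix $\mu$ and $g$ with $I_g(\mu)+P(\nu_g)<\infty$. Choose
$m<\int h_\mu$, so that $I_{g,m}(\mu)=I_g(\mu)$. Testing $J_g$ on constant
functions shows that $\int h_\mu\le\int g$. It suffices to prove that, for $L$
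large, each neighborhood of $(\nu_g,m)$ in $\Pi_L$ contains $(\nu_n,m_n)$ with
probability at least $\exp(-\theta n^2(P(\nu_g)+o(1)))$.

Let $\nu^\delta$ be $\nu_g$ conditioned on $[\delta,\delta^{-1}]$. As
$\delta\to0$, we have $\nu^\delta\to\nu_g$, $P(\nu^\delta)\to P(\nu_g)$, and
\[
b:=\int\log x\,d\nu^\delta-m\ \longrightarrow\ \int g-m>0 .
\]
Take the configurations in $[\delta,\delta^{-1}]^n$ for which $\nu_n$ is close to
$\nu^\delta$, and multiply the smallest $x_k$ by $e^{-bn}$. For small $\delta$,
the resulting configurations lie in the given neighborhood. The map is
injective, and its Jacobian is $e^{-bn}$. It does not decrease the Vandermonde
factor or the factor $x_k^{\theta-1}$ in~\eqref{eq:gas}, and it changes the
remaining factor by $e^{O(n)}$. So it costs only a factor $e^{-O(n)}$ in
probability, and the lower bound follows from the second fact above.
\end{proof}

\end{document}
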